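\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\ee}{\varepsilon}
\newcommand{\nn}{\mathbb{N}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}

\title{Extension of $C(K)$-valued operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for $1<p<\infty$, every operator from a subspace of $L_p$ into a $C(K)$ space extends to $L_p$. This answers a question of Johnson and Zippin. The same holds with any separable UMD space in place of $L_p$. We also prove a converse: for separable $X$, the space $L_p(X)$ has this extension property if and only if $X$ is a UMD space, and the optimal extension constant is a martingale transform constant of $X$. For $L_p$, it is the suppression constant of the Haar system.
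\end{abstract}

\maketitle

\section{Introduction}

A classical theorem of Lindenstrauss and Pe\l czy\'nski \cite{LP} asserts that any operator from a subspace of $c_0$ into a $C(K)$ space extends to $c_0$, with an arbitrarily small increase in norm. Let us say that a separable Banach space $X$ has the \emph{$C(K)$-extension property} if every operator from a subspace of $X$ into a $C(K)$ space extends to $X$. Zippin recast this property as a problem of continuous selection, and showed that $\ell_p$ has it for $1<p<\infty$ (see \cite{Z1,Z2}). The space $\ell_1$ fails the property, although Johnson and Zippin \cite{JZ} proved that operators on its weak$^*$-closed subspaces do extend. They asked whether $L_p=L_p[0,1]$ has the $C(K)$-extension property for $1<p<\infty$, $p\neq 2$ (see also \cite{Z2,K1}). Kalton \cite{K1} characterized the separable spaces in which extension is almost isometric, and thereby obtained the property for Orlicz sequence spaces with separable dual. That theory does not reach $L_p$, in which almost isometric extension fails. In the negative direction, Kalton \cite{K2} constructed a superreflexive space containing $\ell_p$ and an operator from $\ell_p$ into a $C(K)$ space which has no extension. The closest earlier work known to us is also in \cite{K2}, where positive results are obtained for subspaces isomorphic to $\ell_p$ under additional hypotheses on the ambient space, the UMD property among them. To our knowledge, the question for arbitrary subspaces of $L_p$ has remained open.

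Our purpose is to answer this question affirmatively, and to do so for every UMD space. The constant $\beta_p(X)$ below is the largest norm in $L_p(X)$ of an operator which deletes some of the differences of a dyadic martingale. It is defined in Section 2, and it is finite exactly when $X$ is a UMD space. We write $p^*=\max\{p,p/(p-1)\}$.

\begin{theorem}\label{main1}
Fix $1<p<\infty$ and $\ee>0$. Let $X$ be a UMD space, $E$ a subspace of $X$, $K$ a compact Hausdorff space, and $T:E\to C(K)$ an operator with separable range. Then $T$ has an extension $\widetilde{T}:X\to C(K)$ with
$$\|\widetilde{T}\|\leqslant (\beta_p(X)+\ee)\|T\|.$$
In particular, every operator $T$ from a subspace of $L_p$ into $C(K)$ has an extension to $L_p$ of norm at most $(p^*/2+\ee)\|T\|$.
\end{theorem}

Our second result shows that both the hypothesis and the constant in Theorem \ref{main1} are the right ones.

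\begin{theorem}\label{main2}
Fix $1<p<\infty$ and a non-zero separable Banach space $X$.
\begin{enumerate}[(i)]
\item There exist a subspace $E$ of $L_p(X)$ and a norm one operator $T:E\to C[0,\omega^\omega]$ such that every extension of $T$ to $L_p(X)$ has norm at least $\beta_p(X)$.
\item $L_p(X)$ has the $C(K)$-extension property if and only if $X$ is a UMD space.
\item In this case, $\beta_p(X)$ is the infimum of those $\lambda$ for which every operator $T$ from a subspace of $L_p(X)$ into a $C(K)$ space has an extension of norm at most $\lambda\|T\|$.
\end{enumerate}
\end{theorem}

The method has a parallel in the factorization theory of Asplund operators. Causey and Navoyan \cite{CN} factor an operator through a space of prescribed Szlenk index by pressing down the norm of its domain. They define a bracket by one infimum, and then take a second infimum of sums of brackets over all finite decompositions of a vector. The new norm has the desired structure by construction, and an a priori estimate shows that it still dominates the operator. We take a similar second infimum, starting from the function which appears in the proof of the Hahn--Banach theorem. That function has two variables, a vector and a functional, and we decompose both, one at a time. A martingale inequality then plays a role like that of the mixed Schreier upper estimate of \cite{CN}. The correspondence between martingale inequalities and separately convex functions is due to Burkholder \cite{B1}, and a related characterization of UMD spaces through the duality pairing is in \cite{KKV}. The use of Michael's selection theorem in extension problems is due to Zippin \cite{Z1}.

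\section{Martingales}

Banach spaces are over $\mathbb{K}=\rr$ or $\mathbb{C}$, subspaces are closed, and operators are bounded and linear. We fix $1<p<\infty$ and let $1/p+1/q=1$. We write $L_p(X)$ for the Bochner space over $[0,1]$.

For $n\geqslant 0$, let $D_n=\{-1,1\}^n$ carry the uniform probability measure, and let $\E$ denote expectation. For $f:D_n\to X$ and $0\leqslant i\leqslant n$, let $f_i$ be the average of $f$ over the last $n-i$ coordinates. We regard $f_i$ as a function on $D_i$ or on $D_n$, as convenient. Put $d_0f=\E f$ and $d_if=f_i-f_{i-1}$ for $i\geqslant 1$. For $i\geqslant 1$, the value $d_if(\sigma)$ is $\sigma_i$ times a function of $\sigma_1,\ldots,\sigma_{i-1}$. Consequently, for any $g:D_n\to X^*$,
\begin{equation}\label{orth}
\E\langle g,d_if\rangle=\E\langle d_ig,d_if\rangle\qquad (0\leqslant i\leqslant n).
\end{equation}
For $A\subset\{0,\ldots,n\}$, let $P_Af=\sum_{i\in A}d_if$. We define $\beta_p(X)\in[1,\infty]$ to be the least $\beta\geqslant 1$ such that
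$$\|P_Af\|_p\leqslant \beta\|f\|_p$$
for all $n$, $A$, and $f:D_n\to X$, where $\|f\|_p=(\E\|f\|^p)^{1/p}$.

Changing the signs of the differences outside $A$ produces the operator
\begin{equation}\label{signs}
P_A-P_{A^c}=2P_A-I.
\end{equation}
Since the UMD property can be tested on dyadic martingales and for any single exponent, $X$ is a UMD space if and only if $\beta_p(X)<\infty$. Every UMD space is reflexive. For these facts, see \cite[Chapter 4]{HNVW}. Burkholder \cite{B2} showed that for $X=\rr$, the supremum of the norms of the operators \eqref{signs} is $p^*-1$. As $\mathbb{C}$ embeds isometrically into real $L_p$, parts $(i)$ and $(ii)$ of the next proposition give $\beta_p(\mathbb{C})=\beta_p(\rr)$. Thus
\begin{equation}\label{burk}
(p^*-1)/2\leqslant \beta_p(\mathbb{K})\leqslant p^*/2.
\end{equation}

\begin{proposition}\label{basic} Let $X$ be a non-zero Banach space.
\begin{enumerate}[(i)]
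\item If $Y$ is a subspace or a quotient of $X$, then $\beta_p(Y)\leqslant\beta_p(X)$.
\item $\beta_p(L_p(X))=\beta_p(X)$.
\item If $0<b<\beta_p(X)$, then for all sufficiently large $k$ there exists $f:D_{2k}\to X$ such that $\E f=0$, $\|f\|_p=1$, and $\|\sum_{j=1}^kd_{2j}f\|_p>b$.
\end{enumerate}
\end{proposition}

\begin{proof}
$(i)$ This is clear for subspaces. For quotients, lift each of the finitely many values of $f$ with almost the same norm.

$(ii)$ One inequality follows from $(i)$, and the other from Fubini's theorem.

$(iii)$ Choose $h:D_n\to X$ and $A$ with $\|h\|_p=1$ and $\|P_Ah\|_p>b$. For $0\leqslant i\leqslant n$, let $m_i=2i+2$ if $i\in A$ and $m_i=2i+1$ otherwise. For $k>n$, define $f$ on $D_{2k}$ by
$$f(\sigma)=\sigma_{m_0}h(\sigma_{m_1},\ldots,\sigma_{m_n}).$$
Then $d_{m_i}f(\sigma)=\sigma_{m_0}(d_ih)(\sigma_{m_1},\ldots,\sigma_{m_n})$, and all other differences of $f$ vanish. Hence $\E f=0$, $\|f\|_p=1$, and $\|\sum_jd_{2j}f\|_p=\|P_Ah\|_p$.
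\end{proof}

\section{Pressing down}

In this section and the next, $X$ is a UMD space, $\beta=\beta_p(X)$, and $E$ is a subspace of $X$. We define three quantities for $x\in X$ and $w\in E^*$. The first two are
$$\Phi(x,w)=\frac{\beta^p}{p}\|x\|^p+\frac{1}{q}\|w\|^q\qquad\text{and}\qquad [x,w]=\inf_{e\in E}\bigl(\Phi(x+e,w)-\re w(e)\bigr).$$
The bracket is finite, because $p>1$. The linear minorants of $[\cdot,w]$ are extensions of $w$ with controlled norm. To choose them continuously we need lower semicontinuity in $w$, which the bracket need not have. We obtain it by pressing down.

Call a pair of functions $u:D_n\to X$, $v:D_n\to E^*$ \emph{admissible} if for each $1\leqslant i\leqslant n$, at least one of $d_iu$, $d_iv$ is identically zero. The third quantity is
$$\Lambda(x,w)=\inf\Bigl\{\E[u,v]: n\geqslant 0,\ (u,v)\text{ admissible on }D_n,\ \E u=x,\ \E v=w\Bigr\}.$$
The following estimate prevents this infimum from collapsing.

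\begin{lemma}\label{nocollapse}
$\Lambda(0,w)\geqslant 0$ for every $w\in E^*$.
\end{lemma}

\begin{proof}
Let $(u,v)$ be admissible on $D_n$ with $\E u=0$, and let
$$A=\{0\}\cup\{1\leqslant i\leqslant n: d_iv\not\equiv 0\}.$$
Then $d_iu\equiv 0$ for all $i\in A$, so $P_Au=0$. Let $e:D_n\to E$ be any function. By \eqref{orth}, applied in $E$, we have $\E\langle v,d_ie\rangle=0$ for $i\notin A$. Therefore $\E\langle v,e\rangle=\E\langle v,P_Ae\rangle$. Since $P_Ae=P_A(u+e)$, the inequalities of H\"older and Young yield
$$\re\E\langle v,e\rangle\leqslant \|v\|_q\|P_A(u+e)\|_p\leqslant \beta\|v\|_q\|u+e\|_p\leqslant \E\,\Phi(u+e,v).$$
Taking the infimum over the value of $e$ at each point of the finite set $D_n$ gives $\E[u,v]\geqslant 0$.
\end{proof}

\begin{proposition}\label{Lambda}
The function $\Lambda$ has the following properties.
\begin{enumerate}[(i)]
\item $|\Lambda(x,w)|\leqslant \Phi(x,w)$ for all $x\in X$ and $w\in E^*$.
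\item $\Lambda(x+e,w)=\Lambda(x,w)+\re w(e)$ for all $x\in X$, $e\in E$, and $w\in E^*$.
\item $\Lambda$ is convex in each variable separately. For every $R>0$, the functions $\Lambda(\cdot,w)$, $w\in B_{E^*}$, have a common Lipschitz constant on $RB_X$.
\item For each $x\in X$, the function $\Lambda(x,\cdot)$ is weak$^*$ lower semicontinuous on $E^*$.
\end{enumerate}
\end{proposition}

\begin{proof}
We begin by showing that if $x^+=x^-$ or $w^+=w^-$, then
\begin{equation}\label{mid}
\Lambda\Bigl(\frac{x^++x^-}{2},\frac{w^++w^-}{2}\Bigr)\leqslant \frac{\Lambda(x^+,w^+)+\Lambda(x^-,w^-)}{2},
\end{equation}
where for the moment the value $-\infty$ is allowed. Let $(u^+,v^+)$ and $(u^-,v^-)$ be admissible on $D_m$ and $D_l$, with expectations $(x^+,w^+)$ and $(x^-,w^-)$. For $(\theta,\sigma,\tau)\in D_1\times D_m\times D_l=D_{1+m+l}$, put
$$(u,v)(\theta,\sigma,\tau)=\begin{cases}(u^+(\sigma),v^+(\sigma)) & \text{if }\theta=1,\\ (u^-(\tau),v^-(\tau)) & \text{if }\theta=-1.\end{cases}$$
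We have $d_1u=\theta(x^+-x^-)/2$ and $d_1v=\theta(w^+-w^-)/2$, and one of these vanishes. The next $m$ differences of $(u,v)$ are those of $(u^+,v^+)$ multiplied by $1_{\{\theta=1\}}$. The last $l$ are those of $(u^-,v^-)$ multiplied by $1_{\{\theta=-1\}}$. So $(u,v)$ is admissible, and $\E[u,v]$ is the average of $\E[u^+,v^+]$ and $\E[u^-,v^-]$. Taking infima proves \eqref{mid}.

$(i)$ Constant pairs are admissible, so $\Lambda(x,w)\leqslant [x,w]\leqslant \Phi(x,w)$. By Lemma \ref{nocollapse} and \eqref{mid},
$$0\leqslant 2\Lambda(0,w)\leqslant \Lambda(x,w)+\Lambda(-x,w)\leqslant \Lambda(x,w)+\Phi(x,w).$$

$(ii)$ A change of variable gives $[x+e,w]=[x,w]+\re w(e)$. Adding the constant $e$ to $u$ preserves admissibility, and it adds $\re w(e)$ to $\E[u,v]$ when $\E v=w$.

$(iii)$ A midpoint convex function which is bounded on bounded sets is convex. A convex function whose modulus is at most $C$ on $(R+1)B_X$ is $2C$-Lipschitz on $RB_X$. Both assertions now follow from \eqref{mid} and $(i)$.

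$(iv)$ The function $\Lambda(x,\cdot)$ is convex and bounded on bounded sets. Hence it is norm continuous, and therefore weakly lower semicontinuous. Since $E$ is reflexive, the weak and weak$^*$ topologies of $E^*$ agree.
\end{proof}

\section{Selections}

Fix $0<\delta\leqslant 1$. For $w\in B_{E^*}$, let
$$\Gamma(w)=\{z\in X^*: \re z(x)\leqslant \Lambda(x,w)+\delta\text{ for all }x\in X\}.$$

\begin{lemma}\label{Gamma} Let $w\in B_{E^*}$.
\begin{enumerate}[(i)]
\item The set $\Gamma(w)$ is non-empty, convex, and weak$^*$-compact. Each $z\in\Gamma(w)$ satisfies $z|_E=w$ and $\|z\|\leqslant \beta(1+q\delta)^{1/q}$.
\item Let $z\in\Gamma(w)$, let $M$ be a finite dimensional subspace of $X$, and let $\eta>0$. Then $w$ has a weak$^*$-neighborhood $O$ in $B_{E^*}$ such that for every $w'\in O$, some $z'\in\Gamma(w')$ satisfies $\|(z'-z)|_M\|\leqslant\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
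$(i)$ The continuous convex function $\Lambda(\cdot,w)$ has a subgradient at $0$. Since $\Lambda(0,w)\geqslant 0$, this gives $z_0\in X^*$ such that
\begin{equation}\label{z0}
\re z_0(x)\leqslant \Lambda(x,w)\qquad (x\in X).
\end{equation}
In particular, $\Gamma(w)$ is non-empty. It is evidently convex and weak$^*$-closed. Let $z\in\Gamma(w)$. By Proposition \ref{Lambda}$(ii)$, $\re (z(e)-w(e))\leqslant\Lambda(0,w)+\delta$ for all $e\in E$, whence $z|_E=w$. By Proposition \ref{Lambda}$(i)$,
$$\frac{1}{q}\Bigl(\frac{\|z\|}{\beta}\Bigr)^q=\sup_{x\in X}\Bigl(\re z(x)-\frac{\beta^p}{p}\|x\|^p\Bigr)\leqslant \frac1q+\delta.$$
This gives the norm estimate, and with it compactness.

$(ii)$ Let $z_0$ be as in \eqref{z0}. Choose $0<s<1$ so small that $z_1=(1-s)z+sz_0$ satisfies $\|z_1-z\|\leqslant\eta/2$. Then
$$\re z_1(x)\leqslant \Lambda(x,w)+\delta-s\delta\qquad (x\in X).$$
Let $R=4/\eta$. Apply Proposition \ref{Lambda}$(iv)$ at the points of a sufficiently fine finite net of $RB_M$, and use the common Lipschitz constant from Proposition \ref{Lambda}$(iii)$. This gives a weak$^*$-neighborhood $O$ of $w$ in $B_{E^*}$ such that
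$$\Lambda(x,w')\geqslant \Lambda(x,w)-s\delta\qquad (x\in RB_M,\ w'\in O).$$

Fix $w'\in O$, and let $h(x)=\Lambda(x,w')+\delta-\re z_1(x)$. The function $h$ is convex, it is non-negative on $RB_M$, and $h(0)\leqslant 1/q+\delta\leqslant 2$. If $x\in M$, $\|x\|>R$, and $t=R/\|x\|$, then $0\leqslant h(tx)\leqslant th(x)+2$. Thus $h(x)\geqslant-\frac{\eta}{2}\|x\|$ for all $x\in M$. It follows that the convex sets
$$\{(x,a)\in X\times\rr: a>\Lambda(x,w')+\delta\}\quad\text{and}\quad\Bigl\{(x,a)\in M\times\rr: a\leqslant \re z_1(x)-\frac{\eta}{2}\|x\|\Bigr\}$$
are disjoint. The first is open, so they are separated by a closed real hyperplane. The first also projects onto $X$, so this hyperplane is the graph of an affine function. Hence there exist $z'\in X^*$ and $c\in\rr$ such that
\begin{align*}
\re z'(x)+c&\leqslant \Lambda(x,w')+\delta &&(x\in X),\\
\re z_1(x)-\tfrac{\eta}{2}\|x\|&\leqslant \re z'(x)+c &&(x\in M).
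\end{align*}
The second inequality at $x=0$ gives $c\geqslant 0$, so the first gives $z'\in\Gamma(w')$. Replacing $x$ by large multiples of $x$ in the second gives $\|(z_1-z')|_M\|\leqslant\eta/2$. Therefore $\|(z-z')|_M\|\leqslant\eta$.
\end{proof}

We now need Michael's selection theorem. A set-valued map $F$ is \emph{lower semicontinuous} if $\{s:F(s)\cap U\neq\varnothing\}$ is open for every open set $U$.

\begin{theorem}[\cite{Michael}]\label{Michael}
Let $S$ be paracompact, and let $F$ be a lower semicontinuous map from $S$ into the non-empty, closed, convex subsets of a Banach space $Y$. Then there exists a continuous $f:S\to Y$ such that $f(s)\in F(s)$ for all $s\in S$.
\end{theorem}

\begin{corollary}\label{selector}
If $X$ is separable and $\ee>0$, there exists a weak$^*$-to-weak$^*$ continuous map $\phi:B_{E^*}\to(\beta+\ee)B_{X^*}$ such that $\phi(w)|_E=w$ for all $w\in B_{E^*}$.
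\end{corollary}

\begin{proof}
Choose $\delta$ so that $\beta(1+q\delta)^{1/q}\leqslant\beta+\ee$. Let $(x_n)_{n=1}^\infty$ be dense in $B_X$, and define $J:X^*\to\ell_2$ by $Jz=(2^{-n}\re z(x_n))_{n=1}^\infty$. The map $J$ is real linear and injective. It is a weak$^*$-to-norm homeomorphism of $(\beta+\ee)B_{X^*}$ onto its image. By Lemma \ref{Gamma}, the map $w\mapsto J\Gamma(w)$ is lower semicontinuous on the compact space $(B_{E^*},\text{weak}^*)$, and its values are non-empty, compact, and convex. Let $f$ be a continuous selection from Theorem \ref{Michael}, and put $\phi=J^{-1}\circ f$.
\end{proof}

\section{Trees}

We turn to lower estimates. In this section, $X$ is an arbitrary Banach space.

For $k\in\nn$, let $\mathcal{T}_k$ be the set of sequences of non-zero integers of length at most $k$, including the empty sequence. We write $|t|$ for the length of $t$, $t|_j$ for its initial segment of length $j$, and $t^\smallfrown n$ for $t$ followed by $n$. We write $s\preceq t$ if $s$ is an initial segment of $t$, and we let $U_s=\{t\in\mathcal{T}_k:s\preceq t\}$.

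Give $\mathcal{T}_k$ the coarsest topology in which every $U_s$ is clopen. Then $\mathcal{T}_k$ is a countable compact Hausdorff space whose $k^{\text{th}}$ Cantor--Bendixson derivative is $\{\varnothing\}$. If $|t|<k$, every neighborhood of $t$ contains $U_{t^\smallfrown n}$ for all but finitely many $n$.

\begin{lemma}\label{tree}
Suppose that $f:D_{2k}\to X$ satisfies $\E f=0$ and $\|f\|_p=1$. Then there exist a subspace $E$ of $L_p(X)$ and an operator $T:E\to C(\mathcal{T}_k)$ with $\|T\|\leqslant 1$ such that every extension $\widetilde{T}:L_p(X)\to C(\mathcal{T}_k)$ of $T$ satisfies
$$\|\widetilde{T}\|\geqslant \Bigl\|\sum_{j=1}^kd_{2j}f\Bigr\|_p.$$
\end{lemma}

\begin{proof}
Choose $g:D_{2k}\to X^*$ such that $\|g\|_q\leqslant 1$ and $\E\langle g,\sum_jd_{2j}f\rangle=\|\sum_jd_{2j}f\|_p$. Let $\gamma_j=\E\langle g,d_{2j}f\rangle$, so that
\begin{equation}\label{gamma}
\sum_{j=1}^k\gamma_j=\Bigl\|\sum_{j=1}^kd_{2j}f\Bigr\|_p.
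\end{equation}

Let $\rho_t,r_t$, $t\in\mathcal{T}_k$, be independent symmetric $\{-1,1\}$-valued random variables on $[0,1]$. For $t=(n_1,\ldots,n_j)\in\mathcal{T}_k$, let
$$\xi_t=\bigl(\sgn(n_1)\rho_{t|_0},\ r_{t|_1},\ \sgn(n_2)\rho_{t|_1},\ r_{t|_2},\ \ldots,\ \sgn(n_j)\rho_{t|_{j-1}},\ r_{t|_j}\bigr).$$
This random vector is uniformly distributed on $D_{2j}$, and $\xi_s$ is an initial part of $\xi_t$ when $s\preceq t$. Define
$$G_t=g_{2|t|}(\xi_t)\in L_q(X^*)\quad (t\in\mathcal{T}_k),\qquad e_s=(d_{2|s|}f)(\xi_s)\in L_p(X)\quad (\varnothing\neq s\in\mathcal{T}_k).$$
Note that $\|G_t\|_q\leqslant 1$. Let $E$ be the closed span of the vectors $e_s$. For $e\in E$ and $t\in\mathcal{T}_k$, let $Te(t)=\E\langle G_t,e\rangle$, so that $|Te(t)|\leqslant\|e\|_p$.

We claim that
\begin{equation}\label{Te}
Te_s=\gamma_{|s|}1_{U_s}.
\end{equation}
If $s\preceq t$, then $Te_s(t)=\E\langle g_{2|t|},d_{2|s|}f\rangle=\gamma_{|s|}$ by \eqref{orth}. Suppose that $s\not\preceq t$. Then $G_t$ does not involve $r_s$, while $e_s$ is $r_s$ times a function of the other variables. Hence $Te_s(t)=0$, and \eqref{Te} is proved. Since each $U_s$ is clopen, $T$ is an operator from $E$ into $C(\mathcal{T}_k)$ of norm at most $1$.

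For $0\leqslant j<k$, write $d_{2j+1}f(\sigma)=\sigma_{2j+1}a_j(\sigma_1,\ldots,\sigma_{2j})$. For $|t|=j$, let $c_t=\rho_ta_j(\xi_t)\in L_p(X)$. Because $\E f=0$, every $t=(n_1,\ldots,n_k)$ of length $k$ satisfies
\begin{equation}\label{branch}
f(\xi_t)=\sum_{j=1}^k\bigl(\sgn(n_j)c_{t|_{j-1}}+e_{t|_j}\bigr).
\end{equation}
This vector has norm $1$ in $L_p(X)$.

Now let $\widetilde{T}$ extend $T$, and fix $\eta>0$. We choose $n_1,\ldots,n_k$ recursively. Suppose that $s=(n_1,\ldots,n_{j-1})$ has been chosen. Pick $\theta\in\{-1,1\}$ such that $\theta\re(\widetilde{T}c_s)(s)\geqslant 0$. As $\widetilde{T}c_s$ is continuous at $s$, we may choose $n_j$ of sign $\theta$ and of such large modulus that
$$\sgn(n_j)\re(\widetilde{T}c_s)(t')\geqslant-\eta\qquad\text{for all }t'\in U_{s^\smallfrown n_j}.$$
Let $t=(n_1,\ldots,n_k)$. By \eqref{Te} and \eqref{branch},
$$\|\widetilde{T}\|\geqslant \re\bigl(\widetilde{T}(f(\xi_t))\bigr)(t)\geqslant \re\sum_{j=1}^k\gamma_j-k\eta.$$
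Since $\eta$ was arbitrary, \eqref{gamma} finishes the proof.
\end{proof}

\section{Extension and optimality}

\begin{proof}[Proof of Theorem \ref{main1}]
We may assume that $\|T\|=1$.

Case 1: $X$ is separable. Let $\phi$ be as in Corollary \ref{selector}. For $\kappa\in K$, let $\delta_\kappa$ be evaluation at $\kappa$. The map $\kappa\mapsto T^*\delta_\kappa$ is continuous from $K$ into $(B_{E^*},\text{weak}^*)$. Therefore
$$(\widetilde{T}x)(\kappa)=\phi(T^*\delta_\kappa)(x)$$
defines an operator $\widetilde{T}:X\to C(K)$ of norm at most $\beta_p(X)+\ee$. For $e\in E$, we have $(\widetilde{T}e)(\kappa)=(T^*\delta_\kappa)(e)=(Te)(\kappa)$.

Case 2: $X$ is arbitrary. Let $N=\ker T$, let $Q:X\to X/N$ be the quotient map, and let $T_0:E/N\to C(K)$ be the injective, norm one operator induced by $T$. Since $T_0$ has separable range, countably many functionals separate the points of $E/N$. By reflexivity their span is norm dense in $(E/N)^*$, so $E/N$ is separable.

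Every separable subspace of a reflexive space is contained in the separable range of a norm one projection \cite{L}. Let $P$ be such a projection on $X/N$, with range $X_0\supset E/N$. By Proposition \ref{basic}$(i)$, $\beta_p(X_0)\leqslant\beta_p(X)$. Case 1 gives an extension $\widetilde{T}_0$ of $T_0$ to $X_0$ of norm at most $\beta_p(X)+\ee$. Then $\widetilde{T}=\widetilde{T}_0PQ$ is the required extension of $T$.

Finally, $\beta_p(L_p)=\beta_p(\mathbb{K})\leqslant p^*/2$ by Proposition \ref{basic}$(ii)$ and \eqref{burk}. This gives the last statement.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
$(i)$ Fix positive numbers $b_m<\beta_p(X)$ with $b_m\to\beta_p(X)$. By Proposition \ref{basic}$(iii)$ and Lemma \ref{tree}, there exist integers $k_1<k_2<\ldots$, subspaces $E_m$ of $L_p(X)$, and operators $T_m:E_m\to C(\mathcal{T}_{k_m})$ such that $\|T_m\|\leqslant 1$ and every extension of $T_m$ to $L_p(X)$ has norm greater than $b_m$.

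Let $K$ be the one point compactification of the disjoint union of the spaces $\mathcal{T}_{k_m}$. It is countable, and its $\omega^{\text{th}}$ derivative is a single point. By the Mazurkiewicz--Sierpi\'nski theorem, $K$ is homeomorphic to $[0,\omega^\omega]$. Identify $L_p(X)$ isometrically with $(\oplus_mL_p(X))_{\ell_p}$, let $E=(\oplus_mE_m)_{\ell_p}$, and define
$$T:E\to(\oplus_mC(\mathcal{T}_{k_m}))_{c_0}\subset C(K),\qquad T(x_m)_{m=1}^\infty=(T_mx_m)_{m=1}^\infty.$$
Then $0<\|T\|\leqslant 1$. Let $\widetilde{T}$ be an extension of $T$. Restricting $\widetilde{T}$ to the $m^{\text{th}}$ summand, and restricting its values to $\mathcal{T}_{k_m}$, gives an extension of $T_m$. Hence $\|\widetilde{T}\|\geqslant\sup_mb_m=\beta_p(X)$. The operator $T/\|T\|$ is as required.

$(ii)$ If $X$ is not a UMD space, then $\beta_p(X)=\infty$, and the operator in $(i)$ has no extension. If $X$ is a UMD space, so is $L_p(X)$ by Proposition \ref{basic}$(ii)$, and Theorem \ref{main1} applies.

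$(iii)$ The infimum is at least $\beta_p(X)$ by $(i)$. It is at most $\beta_p(L_p(X))=\beta_p(X)$ by Theorem \ref{main1}.
\end{proof}

\begin{rem}
The number $\beta_p(\rr)$ is the supremum of the norms of the coordinate projections of the Haar system in $L_p$. Indeed, each $P_A$ is such a projection. Conversely, the Haar system has the same joint distribution as a dyadic martingale difference sequence with one Haar function at each step. This constant was determined by Choi \cite{Choi}. By Theorem \ref{main2}, Choi's constant is the exact $C(K)$-extension constant of $L_p$. By \eqref{burk}, it tends to $1$ as $p\to 2$, and it grows like $p^*/2$ as $p\to 1$ or $p\to\infty$.
\end{rem}

\begin{rem}
Theorem \ref{main1} also applies to the Schatten classes $S_p$, $1<p<\infty$, and to reflexive Orlicz function spaces, since these are UMD spaces (see \cite{HNVW}). On the other hand, Bourgain \cite{Bo} constructed a superreflexive Banach lattice which is not a UMD space. Such a lattice has a separable closed sublattice $X$ which is not a UMD space. By Theorem \ref{main2}, $L_2(X)$ is then a superreflexive Banach lattice without the $C(K)$-extension property.
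\end{rem}

\begin{rem}
The ordinal $\omega^\omega$ in Theorem \ref{main2} cannot be lowered. For $\omega\leqslant\alpha<\omega^\omega$, the space $C[0,\alpha]$ is isomorphic to $c_0$. By Sobczyk's theorem, operators into it extend from any subspace of any separable space. Also, $L_p(X)$ cannot be replaced by $X$ in Theorem \ref{main2}$(ii)$, because $c_0$ has the $C(K)$-extension property.
\end{rem}

\begin{rem}
We have not determined whether $\ee$ can be removed from Theorem \ref{main1}, or whether that theorem holds for operators with non-separable range. Separability enters only through Corollary \ref{selector}, where Michael's theorem is applied to a metrizable ball of $X^*$.
\end{rem}

\end{document}
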